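# A Spectral Algorithm for List-Decodable Gaussian Estimation in Total Variation Distance, with Optimal List Size and Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study list-decodable estimation of a Gaussian on $\mathbb R^d$ with unknown mean and covariance, when an adversary may replace all but an $\alpha$-fraction of the samples. We give an algorithm that uses $2^{\mathrm{poly}(1/\alpha)}d^{O(1/\alpha^2)}$ samples and time and returns $O(1/\alpha)$ Gaussians, one of which is within total variation distance $1-\alpha^{O(1)}$ of the truth. The previous algorithm for this task, due to Ivkov and Kothari, uses the Sum-of-Squares hierarchy, runs in time $d^{\mathrm{poly}(1/\alpha)}$, returns $2^{\mathrm{poly}(1/\alpha)}$ hypotheses, and achieves distance $1-2^{-\mathrm{poly}(1/\alpha)}$. Our list size is optimal up to a constant factor, and the gap $\alpha^{O(1)}$ is optimal up to a polynomial. We also show that Statistical Query algorithms need complexity $d^{\Omega(1/\alpha^2)}$, which matches our exponent up to a constant factor. The algorithm solves no convex program. It uses eigenvector computations, filtering, and random contractions of Hermite moment tensors.

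## 1 Introduction

Algorithmic robust statistics asks which distributions can be learned efficiently from corrupted data. If a small constant fraction of the samples is corrupted, a high-dimensional Gaussian can be learned in polynomial time with dimension-independent total variation error [DKKLMS16]. If only an $\alpha<1/2$ fraction is clean, the outliers can imitate other Gaussians, and no single answer can be right. In *list-decodable* learning [BBV08, CSV17] the algorithm therefore returns a short list that must contain a good hypothesis.

For a Gaussian with unknown covariance, the goal formulated by Diakonikolas, Kane, Lee, Pensia and Pittas [DKLPP23] is a list of $O(1/\alpha)$ hypotheses, one of which has non-trivial overlap with the true distribution. Here the *overlap* of two distributions is
$$\mathrm{ov}(G,N)=1-d_{\mathrm{TV}}(G,N).$$

Two results approach this goal. Ivkov and Kothari [IK22] obtain overlap $2^{-\mathrm{poly}(1/\alpha)}$ using Sum-of-Squares, in time $d^{\mathrm{poly}(1/\alpha)}$ and with $2^{\mathrm{poly}(1/\alpha)}$ hypotheses. They suggest that the list size can be reduced to $O(1/\alpha)$, and they cite a Statistical Query (SQ) lower bound of $d^{\Omega(1/\alpha)}$. The spectral algorithm of [DKLPP23] runs in time $\mathrm{poly}(d/\alpha)$ and returns $O(1/\alpha)$ hypotheses, but only bounds the relative Frobenius error. Such a bound allows the true Gaussian to be arbitrarily thin in a few directions, so it implies no overlap.

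These results leave open the right list size, the right overlap, the right exponent of $d$, and whether Sum-of-Squares is needed. We address all four with one algorithm.

### 1.1 Our Results

**Definition 1.1 (Corruption model).** A multiset $S$ of i.i.d. samples from $G$ is drawn, its size having been fixed in advance. A computationally unbounded adversary inspects $S$ and produces a multiset $T$. We call $T$ an *$\alpha$-corrupted sample* from $G$ if $|S\cap T|\ge\alpha\max(|S|,|T|)$. The algorithm receives $T$ and $\alpha$.

The case $|S|=|T|$ is the strong contamination model of [IK22], in which the adversary chooses which samples survive. The model of [DKLPP23] is also included, with $\alpha/2$ in place of $\alpha$.

**Theorem 1.2 (List-Decodable Estimation in Total Variation Distance).** *There are an absolute constant $C$ and a randomized algorithm with the following guarantee. Let $\alpha\in(0,1/2)$, and let $G=\mathcal N(\mu,\Sigma)$ be any Gaussian on $\mathbb R^d$ with $\Sigma\succ0$. Given an $\alpha$-corrupted sample from $G$ of size*
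$$n\ge 2^{\alpha^{-C}}d^{\,C/\alpha^2},$$
*the algorithm runs in time $n^{O(1)}$ and returns at most $C/\alpha$ Gaussians. With probability at least $0.99$, one of them, $N$, satisfies $d_{\mathrm{TV}}(G,N)\le1-\alpha^{C}$.*

No bound on $\mu$ or on the condition number of $\Sigma$ is assumed. By Lemma 2.3 below, the covariance of $N$ also approximates $\Sigma$ within a factor $\mathrm{poly}(1/\alpha)$ in every direction.

| | Time | List size | Overlap | Method |
|---|---|---|---|---|
| [DKLPP23] | $\mathrm{poly}(d/\alpha)$ | $O(1/\alpha)$ | none | spectral |
| [IK22] | $d^{\mathrm{poly}(1/\alpha)}$ | $2^{\mathrm{poly}(1/\alpha)}$ | $2^{-\mathrm{poly}(1/\alpha)}$ | Sum-of-Squares |
| Theorem 1.2 | $2^{\mathrm{poly}(1/\alpha)}d^{O(1/\alpha^2)}$ | $O(1/\alpha)$ | $\alpha^{O(1)}$ | spectral |

Our second result shows that SQ algorithms cannot improve the exponent. It holds even if the adversary only adds points, and even for very long lists and very small overlap. Recall that an SQ algorithm accesses a distribution $P$ by querying functions $f:\mathbb R^d\to[-1,1]$, and receives $\mathbf E_Pf$ up to an additive *tolerance*.

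**Theorem 1.3 (SQ Lower Bound).** *Fix $\alpha\in(0,1/2)$ and $\omega\in(0,1)$. Let $m$ be the largest odd integer with $m\le1/\alpha^2$, and let $d$ be sufficiently large. Suppose that, for every Gaussian $G$ and every distribution $P\ge\alpha G$, an SQ algorithm with access to $P$ returns at most $e^{\sqrt d/10}$ Gaussians, and with probability at least $1/2$ one of them has overlap at least $\omega$ with $G$. Then the algorithm makes more than $e^{\sqrt d/10}$ queries, or a query of tolerance $O_{\alpha,\omega}(d^{-m/4})$.*

Remark 6.2 shows that $\Omega(1/\alpha)$ hypotheses are necessary, and that no dimension-independent list can guarantee overlap better than $\alpha^{\Omega(1)}$.

We measure time with unit-cost real arithmetic, including eigendecompositions and Gaussian sampling. We have not optimized the factor $2^{\mathrm{poly}(1/\alpha)}$. The work [IK22] also treats bit complexity, singular covariances and some non-Gaussian distributions, which we do not.

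### 1.2 Overview of Techniques

We design a randomized procedure that finds one good hypothesis with probability $2^{-\mathrm{poly}(1/\alpha)}$. We then repeat it and shorten the resulting list.

Suppose first that $G$ is well conditioned and that our current hypothesis is the standard Gaussian $\gamma$. Our starting point is that the likelihood ratio test between *any* Gaussian and $\gamma$ can be imitated by a nonnegative polynomial of degree $O(1/\alpha^2)$ (Lemma 3.1). Only one situation needs this degree, namely a single very thin direction, and the same situation gives the lower bound. If the hypothesis is bad, the polynomial is large on the surviving inliers. It must then correlate with a Hermite moment tensor of the data.

Filtering bounds the norm of the order-$j$ tensor by $\mathrm{poly}(1/\alpha)^j$. Searching its significant singular subspace exhaustively could take doubly exponential time. Instead, we contract all but one of its modes with random Gaussian vectors. With probability $2^{-\mathrm{poly}(1/\alpha)}$, the result has correlation $\mathrm{poly}(\alpha)$ with the unknown direction (Lemma 3.3).

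We use this in two ways. The many small eigenvalues of $\Sigma-I$ are corrected by projected descent in the space of matrices. The mean and the few large eigenvalues are handled by growing a subspace one vector at a time, conditioning on the coordinates found so far.

For a general $G$, we first run a randomized version of the multifilter of [DKLPP23]. After this, only very thin directions can prevent $G$ from being well conditioned. Adding a little noise removes them, and the hypothesis learned from the noisy data reveals a narrow slab containing the inliers. Restricting to the slab discards a $\mathrm{poly}(\alpha)$ fraction of the data. The number of restrictions is therefore independent of the condition number.

Finally, likelihood ratio tests between the candidates reduce the list to size $O(1/\alpha)$.

### 1.3 Related Work

List-decodable learning was introduced in [BBV08] and brought to high-dimensional estimation in [CSV17]. Multifiltering and the pruning of long lists were developed for mean estimation in [DKS18]. Linear regression and subspace recovery, which are special cases of covariance estimation, were studied in [KKK19, RY20, BK21]. Those papers use low-degree approximations to the indicator of a short interval, as does one case of Lemma 3.1. The closest work is [IK22], which has recently been used as a subroutine in quantum state tomography [ACCLM26].

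Several of our steps adapt earlier ideas.

- Step 2 of Algorithm 1 and its analysis follow [DKLPP23].
- Alternating coarse estimation with restriction to a slab follows [IK22].
- Hermite filtering followed by a search in a subspace was used for mean estimation in [CCKL25].
- Growing a subspace by conditioning on small cubes was used for multi-index models in [DIKZ25].
- Random contraction is a standard device in tensor decomposition [BKS15, MSS16].

The hard instance in Theorem 1.3 is the Gauss–Hermite construction of [DKS17]; see also [DKPPS21, DKRS23]. All we add to it is the observation that its central component has weight at least $m^{-1/2}$.

### 1.4 Organization

Section 2 contains notation, standard facts and the deterministic conditions. Section 3 proves three general tools, and Section 4 applies them to well-conditioned Gaussians. Sections 5 and 6 prove Theorems 1.2 and 1.3. Routine proofs are in Appendix A.

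## 2 Preliminaries

### 2.1 Basic Notation

We write $|x|$ for the Euclidean norm of a vector, $\|M\|$ for the Frobenius norm of a matrix or tensor, and $\|M\|_{\mathrm{op}}$ for the operator norm. For subspaces $U,V$, the symbols $\Pi_U$, $x_U$, $G_U$ and $\Sigma_{UV}$ denote the orthogonal projection, the projected vector, the marginal and the matrix block. The standard Gaussian in any dimension is $\gamma$. We identify a nondegenerate Gaussian with its density, so a set such as $\{G\le KN\}$ is defined by one quadratic inequality. The total mass of a measure $P$ is $|P|$.

Decreasing $\alpha$ preserves Definition 1.1. In Sections 2–5 we may therefore assume that $\alpha$ is below a sufficiently small absolute constant. We set
$$L=\ln(1/\alpha),\qquad \ell=2\lceil 2L\rceil,$$
so that $\ell$ is even and $e^{-\ell}\le\alpha^4$. The integer $t=O(1/\alpha^2)$ is fixed by Lemma 3.1. The letters $C,c$ denote absolute constants that may change between occurrences.

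The symmetric Hermite tensors $H_j(x)$ are defined by
$$e^{\langle\xi,x\rangle-|\xi|^2/2}=\sum_{j\ge0}\langle H_j(x),\xi^{\otimes j}\rangle/\sqrt{j!}.$$
Every polynomial has an expansion $p=\sum_j\langle p_j,H_j\rangle$, where $p_j=\mathbf E_\gamma[pH_j]$ and $\mathbf E_\gamma p^2=\sum_j\|p_j\|^2$.

### 2.2 Miscellaneous Facts

**Fact 2.1** (see [OD14, Ver18]). *In (a) and (b), norms and probabilities are taken under $\gamma$.*

*(a) If $f$ has degree at most $j$ and $q\ge2$, then $\|f\|_q\le(q-1)^{j/2}\|f\|_2$ and $\|f\|_2\le e^j\|f\|_1$.*

*(b) Let $f(y)=y^\top Ay-\operatorname{tr}A+\langle b,y\rangle$ with $A$ symmetric. Then*
$$\|f\|_\ell\le C\big(\sqrt L(\|A\|+|b|)+L\|A\|_{\mathrm{op}}\big).$$
*By Markov's inequality, $|f|$ is at most $e$ times this bound with probability at least $1-\alpha^4$.*

*(c) Every univariate Gaussian $X$ satisfies $\Pr[X^2<c\epsilon^2\,\mathbf EX^2]\le\epsilon$.*

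The next three lemmas are proved in Appendix A.

**Lemma 2.2.** *Let $G$ and $N$ be nondegenerate Gaussians with covariances $\Sigma\preceq4\Sigma'$, respectively. If $\mathrm{KL}(G\|N)\le D$ and $D\ge L$, then $G(G>e^{CD}N)\le\alpha^4$.*

**Lemma 2.3.** *Suppose two Gaussians have overlap at least $\omega$. Let $a,a'$ and $\sigma,\sigma'$ be their means and standard deviations along a common direction. Then $\sigma'\le3\omega^{-3/2}\sigma$ and $|a-a'|\le2(\sigma+\sigma')/\sqrt\omega$.*

**Lemma 2.4.** *(a) Let $G=\mathcal N(\mu,\Sigma)$ with $|\mu|\le B$ and $\|\Sigma-I\|\le B$, where $B\ge1$. For $j\ge1$ and every symmetric unit tensor $a$, we have $\mathbf E_G\langle a,H_j\rangle^2\le(CjB)^{2j}$.*

*(b) If $p\ge0$ has degree at most $t$, then $\|p_j\|\le e(2t)^{j/2}\,\mathbf E_\gamma p$.*

### 2.3 Deterministic Conditions

The analysis uses two parameters, $r_0=\mathrm{poly}(1/\alpha)$ and $\epsilon_0=2^{-\mathrm{poly}(1/\alpha)}$. They are chosen last, with $r_0$ sufficiently large and $\epsilon_0$ sufficiently small.

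**Definition 2.5 (Representative sample).** An empirical distribution $\widehat G$ is *representative* for $G$ if the following hold.

- **(D1)** $|\widehat G(A)-G(A)|\le\epsilon_0$ for every set $A$ defined by at most $r_0$ simultaneous polynomial inequalities, strict or weak, of degree at most $2t$.
- **(D2)** $\mathbf E_{\widehat G}f^2\le2\,\mathbf E_Gf^2$ for every polynomial $f$ of degree at most $t$.

Both conditions are preserved when the same affine map is applied to $G$ and $\widehat G$, even if the map depends on the data. The following lemma is proved in Appendix A.

**Lemma 2.6.** *A sample of size at least $2^{\mathrm{poly}(1/\alpha)}d^{O(t)}$ from a nondegenerate Gaussian on $\mathbb R^{2d}$ is representative with probability at least $0.995$.*

**Definition 2.7 (Instance).** An *instance* for $G$ is a finitely supported measure $P$ with $|P|\le1$, together with a measure $P_{\mathrm{in}}$ such that
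$$P_{\mathrm{in}}\le P,\qquad P_{\mathrm{in}}\le\widehat G,\qquad |P_{\mathrm{in}}|\ge\alpha/2,$$
where $\widehat G$ is representative for $G$. Algorithms see only $P$.

Whenever we reweight, delete or transform points of $P$, we do the same to $P_{\mathrm{in}}$. *Filtering with a score* $h\ge0$ means multiplying the weight of each point $x$ by $1-h(x)/\max h$, where the maximum is over the support of $P$. This deletes at least one point. The ratio of inlier mass removed to total mass removed is $\int h\,dP_{\mathrm{in}}\big/\int h\,dP$.

## 3 From Likelihood Ratios to Directions

### 3.1 Certificate Lemma: Low-Degree Polynomials Detect Large Likelihood Ratios

**Lemma 3.1.** *There are an absolute constant $C_0$ and an integer $t=O(1/\alpha^2)$ with the following property. For every nondegenerate Gaussian $G'$, in any dimension, there is a polynomial $p\ge0$ of degree at most $t$ such that*
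$$\mathbf E_\gamma\,p\le\alpha/10^4\qquad\text{and}\qquad G'\big(p<1\text{ and }G'>\alpha^{-C_0}\gamma\big)\le\alpha^3 .$$

*Proof.* Rotate so that $G'=\bigotimes_i\mathcal N(\nu_i,\sigma_i^2)$, and let $\lambda_i=\sigma_i^2-1$. Put
$$I=\{i:\sigma_i^2\le2\},\qquad J=\{i:\sigma_i^2>2\},\qquad I_0=\{i:\sigma_i^2<1/2\}.$$
Choose constants $c_1,c_2,c_3,c_4$, each sufficiently large in terms of the previous ones. In each case below we assume that the earlier cases fail. In Cases 1–5 we prove the stronger statement $G'(p<1)\le\alpha^3$.

In Cases 1–3 we find $Q$ of degree at most two and $\theta>0$ such that
$$\|Q\|_{L^\ell(\gamma)}\le\theta/e\qquad\text{and}\qquad G'(Q\ge\theta)\ge1-\alpha^4 .$$
Then $p=(Q/\theta)^\ell$ works. In each of these cases, both inequalities follow from Fact 2.1(b).

*Case 1: $|\nu_I|^2\ge c_1L$.* Take $Q=\langle\nu_I,x\rangle/|\nu_I|$ and $\theta=|\nu_I|/2$. Under $G'$, the variable $Q$ has mean $2\theta$ and variance at most $2$.

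*Case 2: $\Lambda:=\sum_{I}\lambda_i^2\ge c_2L$.* Take $Q=\sum_I\lambda_i(x_i^2-1)$ and $\theta=\Lambda/2$. Under $G'$, its mean is $\Lambda+\sum_I\lambda_i\nu_i^2\ge\Lambda-c_1L$. Its deviation from the mean is at most $C(\sqrt{L\Lambda}+\sqrt{c_1}L)\le\Lambda/4$ with probability $1-\alpha^4$.

*Case 3: $|J|\ge c_2L$.* Take $Q=\sum_J(x_i^2-1)$ and $\theta=|J|/2$. Under $G'$, the sum $\sum_Jx_i^2$ stochastically dominates $2\chi^2_{|J|}$.

From now on, $|I_0|\le4c_2L$ and $|\nu_{I_0}|^2\le c_1L$. For odd $m$, let $k_m(r)=\pm T_m(r/m)/r$, where $T_m$ is the Chebyshev polynomial. Choose the sign so that $k_m(r)=\sin(m\arcsin(r/m))/r$ on $[-m,m]$. This is an even polynomial of degree $m-1$, and
$$\begin{aligned}
k_m(r)&\ge1/2&&\text{for }|r|\le1,\\
|k_m(r)|&\le\min(1,1/|r|)&&\text{for }|r|\le m,\\
|k_m(r)|&\le(2|r|/m)^m&&\text{for }|r|\ge m .
\end{aligned}$$

*Case 4: $\sigma_i\le\alpha^3$ for some $i$.* Let $s=\alpha/10^5$ and $r=(x_i-\nu_i)/s$. Let $m$ be the least odd integer above $100/s^2$, and take $p=4k_m(r)^2$. By Chebyshev's inequality, $G'(p<1)\le\sigma_i^2/s^2\le\alpha^3$. Under $\gamma$, the density of $r$ is at most $s/\sqrt{2\pi}$, and $\|r\|_{2m}\le(\sqrt{2m}+\sqrt{c_1L})/s\le m/4$. Hence
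$$\mathbf E_\gamma p\le\frac{4s}{\sqrt{2\pi}}\int\min(1,r^{-2})\,dr+4\,\mathbf E_\gamma(2r/m)^{2m}\le6.4s+4^{1-m}\le\frac{\alpha}{10^4}.$$
The degree is $O(1/\alpha^2)$.

*Case 5: $\sum_{I_0}\ln(1/\sigma_i)\ge c_4L$.* Let $s_i=\max(\sigma_i,\sqrt\alpha)$. Since every $\sigma_i>\alpha^3$, we have $\prod_{I_0}s_i\le\alpha^{c_4/6}$. Define $r\ge0$ by
$$r^2=\frac1{c_3L}\sum_{i\in I_0}\frac{(x_i-\nu_i)^2}{s_i^2}.$$
Let $m$ be the least odd integer above $100\ell/\alpha$, and take $p=(2k_m(r))^\ell$. This is a polynomial in $x$ of degree $O(L^2/\alpha)$. By Fact 2.1(b), $G'(r\le1)\ge1-\alpha^4$.

Under $\gamma$ we have $\mathbf E\,e^{-(x_i-\nu_i)^2/s_i^2}\le s_i$. Markov's inequality gives $\gamma(r\le8)\le\alpha^{c_4/6-64c_3}$. Also, $r^2$ is at most $1/\alpha$ times the average of $(x_i-\nu_i)^2$ over $I_0$. Thus $\|r\|_{m\ell}\le\alpha^{-1/2}(\sqrt{m\ell}+\sqrt{c_1L})\le m/4$. Splitting the range of $r$ at $8$ and at $m$ yields
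$$\mathbf E_\gamma p\le2^\ell\alpha^{c_4/6-64c_3}+4^{-\ell}+2^{\ell-m\ell}\le\alpha/10^4 .$$

*Case 6: none of the above.* The quantity $\lambda_i-\ln(1+\lambda_i)$ is at most $\lambda_i^2$ on $I\setminus I_0$, and at most $2\ln(1/\sigma_i)$ on $I_0$. Therefore $\mathrm{KL}(G'_I\|\gamma)=O(L)$. By Lemma 2.2, $G'_I\le\alpha^{-C}\gamma$ except with $G'$-probability $\alpha^4$.

On the remaining coordinates, $G'_J/\gamma\le\exp(\frac12\sum_Jx_i^2)$ pointwise. Take $p=\big(\sum_Jx_i^2/(c_3L)\big)^\ell$. Since $|J|\le c_2L$, we have $\mathbf E_\gamma p\le e^{-\ell}$. Wherever $p<1$, we have $G'_J\le\alpha^{-c_3/2}\gamma$. The claim follows with $C_0=C+c_3/2$. ∎

### 3.2 Filtering: Bounding the Moment Tensors

**Lemma 3.2.** *Given a finitely supported measure $P$ with $|P|\le1$ and a number $K_0\ge1$, one can compute, in time polynomial in the support size and the tensor size, symmetric tensors $M_1,\dots,M_t$ with $\|M_j\|\le K_0^j/\alpha^2$ and the following property. Suppose that a measure $P_{\mathrm{in}}\le P$ and a polynomial $p\ge0$ of degree at most $t$ satisfy:*

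*(i) $\int|\langle a,H_j\rangle|\,dP_{\mathrm{in}}\le K_0^j$ for all $1\le j\le t$ and all symmetric unit tensors $a$;*

*(ii) $\mathbf E_\gamma p\le\alpha/10^4$ and $P_{\mathrm{in}}(p\ge1)\ge\alpha/10^3$.*

*Then $|\langle p_j,M_j\rangle|\ge\alpha^2/t$ for some $1\le j\le t$.*

*Proof.* Let $M_j=\int H_j\,dP$ for the current measure $P$. While some $j$ has $\|M_j\|>K_0^j/\alpha^2$, filter with the score $h=|\langle M_j,H_j\rangle|/\|M_j\|$. Each step deletes a point, so the process ends.

At each step, $\int h\,dP\ge\|M_j\|$, while $\int h\,dP_{\mathrm{in}}\le K_0^j$ by (i). The total inlier mass removed is therefore at most $\alpha^2$. For the final measure,
$$\sum_{j\ge1}\langle p_j,M_j\rangle=\int p\,dP-|P|\,\mathbf E_\gamma p\ge\frac\alpha{10^3}-\alpha^2-\frac\alpha{10^4}\ge\alpha^2 .\qquad∎$$

### 3.3 Random Contraction: Extracting a Direction

For a symmetric order-$j$ tensor $M$ over a Euclidean space, the procedure $\mathrm{Contract}(M)$ draws independent standard Gaussian vectors $g_1,\dots,g_{j-1}$. It computes $u_0=M(g_1,\dots,g_{j-1},\cdot)$ and returns $u=u_0/|u_0|$.

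**Lemma 3.3.** *Let $K\ge1$ and $|v|\le1$. Suppose that $\|M\|\le K^j$ and $|\langle M,v^{\otimes j}\rangle|\ge K^{-j}$. With probability at least $\exp(-O(j^2K^4))$, the output of $\mathrm{Contract}(M)$ satisfies $|\langle u,v\rangle|\ge1/(5K^2)$.*

*Proof.* Let $f_i$ be the norm of the tensor obtained by contracting $i$ modes of $M$ with $v$, and put $w=2K^2$. Since $f_jw^j>f_0$, the maximum of $f_iw^i$ is attained at some index $a+1\ge1$. Thus $f_i\le w^{a+1-i}f_{a+1}$ for all $i$, and $f_{a+1}>0$.

Let $\beta=\sqrt j\,w$. Consider first the shifted experiment in which $g_1,\dots,g_a$ have mean $\beta v$. Expanding by multilinearity produces orthogonal terms, so
$$\mathbf E|u_0|^2=\sum_{i\le a}\binom ai\beta^{2i}f_i^2\le w^2(\beta^2+w^2)^af_{a+1}^2\le ew^2\beta^{2a}f_{a+1}^2 .$$
The same expansion shows that $Z=\langle u_0,v\rangle^2$ satisfies $\mathbf EZ\ge\beta^{2a}f_{a+1}^2$.

Let $\mathcal E$ be the event $Z>|u_0|^2/(2ew^2)$. The two estimates give $\mathbf E[Z\mathbf 1_{\mathcal E}]\ge\mathbf EZ/2$. By Fact 2.1(a), $\mathbf EZ^2\le9^j(\mathbf EZ)^2$. By Cauchy–Schwarz, $\mathcal E$ has probability at least $9^{-j}/4$ in the shifted experiment.

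The likelihood ratio of the shifted experiment to the actual one has second moment at most $e^{a\beta^2}$. Another application of Cauchy–Schwarz shows that $\mathcal E$ has actual probability at least $81^{-j}e^{-a\beta^2}/16$. On $\mathcal E$ we have $|\langle u,v\rangle|>1/(\sqrt{2e}\,w)\ge1/(5K^2)$. ∎

## 4 Analysis of the Well-Conditioned Case

Call $\mathcal N(\mu,\Sigma)$ *$B$-regular* if $|\mu|\le B$, $\|\Sigma-I\|\le B$ and $\Sigma\succeq I/B$.

**Proposition 4.1.** *There is an absolute constant $C_1$ such that the following holds for every fixed $b\ge3$ and all sufficiently small $\alpha$. Let $B=\alpha^{-b}$. Given an instance for a $B$-regular Gaussian $G$, a randomized procedure returns a nondegenerate Gaussian $N$ that satisfies*
$$P_{\mathrm{in}}(G\le\alpha^{-C_1}N)\ge\alpha/5\tag{1}$$
*with probability at least $2^{-\mathrm{poly}(1/\alpha)}$. Its running time is polynomial in $d^t$, $2^{\mathrm{poly}(1/\alpha)}$ and the support size of $P$.*

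In this section the degrees of the polynomials in $1/\alpha$ may depend on $b$. The constants $C$ and $C_1$ do not, and Section 5 relies on this. To *guess* an object means to choose it uniformly from a known set of size $2^{\mathrm{poly}(1/\alpha)}$. We make $\mathrm{poly}(1/\alpha)$ guesses and calls to Contract, so it suffices to analyze a run in which all of them succeed.

### 4.1 Correcting the Small Eigenvalues

**Lemma 4.2.** *In the setting of Proposition 4.1, with probability $2^{-\mathrm{poly}(1/\alpha)}$ one can find an invertible matrix $W$ such that the image of $G$ under $W$ is $4B$-regular and has the following form. Its mean lies in a subspace $E$ of dimension at most $\mathrm{poly}(1/\alpha)$, and its covariance is $I+\Delta_E+R$, where*
$$\Delta_E=\Pi_E\Delta_E\Pi_E,\qquad\|R\|\le C\sqrt L,\qquad\|R\|_{\mathrm{op}}\le(4B)^{-2}.$$

*Proof.* Let $\tau\le B^{-3}$ be a parameter chosen below. Let $\mathcal K$ be the set of symmetric matrices of operator norm at most $\tau$. Write $\Delta=\Sigma-I$, and let $\Delta^*$ be the Euclidean projection of $\Delta$ onto $\mathcal K$. It is obtained by clipping the eigenvalues to $[-\tau,\tau]$, so $\Delta-\Delta^*$ has rank at most $B^2/\tau^2$.

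We maintain a matrix $D\in\mathcal K$, starting from $D=0$, and decrease $\delta=\|\Delta^*-D\|\le B$. Put $W=(I+D)^{-1/2}$, so that $\|W-I\|_{\mathrm{op}}\le\tau$. The image of $G$ under $W$ is $G'=\mathcal N(\mu',\Sigma')$, where
$$\mu'=W\mu,\qquad\Sigma'=I+W(\Delta-D)W.$$
Since $\|\Delta-D\|\le2B$, this Gaussian is $4B$-regular.

If $\delta\le C'\sqrt L$ for a large absolute constant $C'$, we are done. Indeed, take $\Delta_E=W(\Delta-\Delta^*)W$ and $R=W(\Delta^*-D)W$, and let $E$ be spanned by $\mu'$ and the range of $\Delta_E$. We guess when to stop. It remains to make progress when $\delta>C'\sqrt L$. We work with the transformed instance.

*A test polynomial.* Let $A=(\Delta^*-D)/\delta$ and $Q(x)=x^\top Ax-\operatorname{tr}A$. Then $\|A\|=1$ and $\|A\|_{\mathrm{op}}\le2\tau$. Projection onto a convex set satisfies $\langle\Delta-\Delta^*,\Delta^*-D\rangle\ge0$, so $\langle A,\Delta-D\rangle\ge\delta$. Hence
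$$\mathbf E_{G'}Q=\langle A,\Sigma'-I\rangle+\mu'^\top A\mu'\ge\delta-6\tau B-8\tau B^2\ge\delta-1 .$$
The matrix $\Sigma'^{1/2}A\Sigma'^{1/2}$ has Frobenius norm at most $\|A\Sigma'\|\le1+8\tau B\le2$, and operator norm at most $10\tau B\le1/L$. Also $|2\Sigma'^{1/2}A\mu'|\le1$. By Fact 2.1(b), $Q\ge e^3\sqrt\ell$ with $G'$-probability at least $1-\alpha^4$. By (D1), the polynomial
$$p=\big(Q/(e^3\sqrt\ell)\big)^\ell$$
satisfies $P_{\mathrm{in}}(p\ge1)\ge\alpha/4$.

*Its Hermite expansion.* For complex $z$ with $|z|\le\sqrt\ell$, a Gaussian integral gives
$$\mathbf E_\gamma\big[e^{zQ}e^{\langle\xi,x\rangle-|\xi|^2/2}\big]=\psi(z)\,e^{\xi^\top A_z\xi},\qquad A_z=zA(I-2zA)^{-1}.$$
Here $\psi(z)=\prod_ie^{-za_i}(1-2za_i)^{-1/2}$, where the $a_i$ are the eigenvalues of $A$. Since $|2za_i|\le1/2$, we have
$$|\psi(z)|\le e^{2\ell},\qquad\|A_z\|\le2\sqrt\ell,\qquad\|A_z-zA\|\le8\ell\tau .$$
The odd Hermite coefficients of $e^{zQ}$ vanish. Its coefficient of order $2j$ is the symmetrization of $\psi(z)A_z^{\otimes j}\sqrt{(2j)!}/j!$. We extract the coefficient of $z^\ell$ by Cauchy's formula on $|z|=\sqrt\ell$. Using $\ell!\le\ell^\ell$ and $\sqrt{(2j)!}\le2^jj!$, we obtain $\mathbf E_\gamma p\le e^{-\ell}$ and, for every symmetric tensor $M$,
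$$|\langle p_{2j},M\rangle|\le2^j\max_{|z|=\sqrt\ell}|\langle M,A_z^{\otimes j}\rangle| .\tag{2}$$

*A descent direction.* By (D2) and Lemma 2.4(a), condition (i) of Lemma 3.2 holds with $K_0=CtB$. That lemma and (2) give $j\ge1$ and $z$ such that $|\langle M_{2j},A_z^{\otimes j}\rangle|\ge2^{-j}\alpha^2/t$.

As a function of real $\theta$, the expression $\langle M_{2j},\mathrm{Re}(e^{-\mathrm i\theta}A_z)^{\otimes j}\rangle$ has $2^{-j}\langle M_{2j},A_z^{\otimes j}\rangle$ as one of its Fourier coefficients. So for some $\theta$, the real matrix $v=\mathrm{Re}(e^{-\mathrm i\theta}A_z)/(2\sqrt\ell)$ satisfies
$$\|v\|\le1,\qquad|\langle M_{2j},v^{\otimes j}\rangle|\ge(8\sqrt\ell)^{-j}\alpha^2/t .$$
Guess $j$, and regard $M_{2j}$ as a symmetric order-$j$ tensor over $\mathbb R^{d\times d}$. Lemma 3.3 applies with some $K=\mathrm{poly}(1/\alpha)$ that does not depend on $\tau$. Contract then returns a symmetric matrix $u$ with $\|u\|=1$ and $|\langle u,v\rangle|\ge\kappa:=1/(5K^2)$.

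Now fix $\tau=\min(B^{-3},\kappa/(8\sqrt\ell))$. The matrix $v$ is within $4\sqrt\ell\,\tau\le\kappa/2$ of $sA$ for some $|s|\le1/2$. Therefore $|\langle u,A\rangle|\ge\kappa$, and $|\langle u,\Delta^*-D\rangle|\ge\kappa$. Guess the sign, and replace $D$ by the projection of $D\pm\kappa u$ onto $\mathcal K$. Projection does not increase the distance to $\Delta^*\in\mathcal K$, so $\delta^2$ decreases by at least $\kappa^2$. There are at most $B^2/\kappa^2$ steps. ∎

### 4.2 Finding the Remaining Subspace

*Proof of Proposition 4.1.* Statement (1) is invariant under invertible affine maps. We may therefore apply Lemma 4.2 and rename $4B$ as $B$. Let $k=\mathrm{poly}(1/\alpha)$ be the resulting bound on $\dim E$.

We grow a known subspace $U$, starting from $\{0\}$. Set $\zeta=B^{-4}$. For the analysis, let $F\subseteq U^\perp$ be the span of the left singular vectors of $\Pi_{U^\perp}\Pi_E$ whose singular values are at least $\zeta$. Put $V=U\oplus F$ and $Z=V^\perp$. Then $\dim F\le k$, and
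$$\|\Pi_Z\Pi_E\|_{\mathrm{op}}\le\zeta,\qquad|\Pi_Eu|\ge\zeta|\Pi_Fu|\quad\text{for all }u\in U^\perp.\tag{3}$$
Let $G^z$ be the conditional law of $x_{U^\perp}$ given $x_U=z$, and define
$$\mathcal B=\big\{x:\ G^{x_U}_F(x_F)>2\alpha^{-C_0}\gamma(x_F)\big\}.$$
This set is defined by one quadratic inequality.

**Claim 4.3 (Progress).** *There is $\kappa\ge\mathrm{poly}(\alpha)$, not depending on $r=\dim U$, with the following property. If $P_{\mathrm{in}}(\mathcal B)\ge\alpha/4$, then with probability $2^{-\mathrm{poly}(r+1/\alpha)}$ one can find a unit vector $u\in U^\perp$ with $|\Pi_Fu|\ge\kappa$.*

*Proof.* Write $\perp$ for $U^\perp$. The law $G^z$ has mean and covariance
$$\nu(z)=\mu_\perp+\Sigma_{\perp U}\Sigma_{UU}^{-1}(z-\mu_U),\qquad\Sigma_0=\Sigma_{\perp\perp}-\Sigma_{\perp U}\Sigma_{UU}^{-1}\Sigma_{U\perp}.$$
By regularity, the subtracted matrix has trace at most $B^3$. Thus $\|\Sigma_0-I\|\le2B^3$ and $\mathbf E_G|\nu(x_U)|^2\le2B^3$. Also $\Sigma_0\succeq I/B$, and $\nu$ is $B^2$-Lipschitz.

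*Choosing a cell.* A centered cube in $U$ of side $\mathrm{poly}(r+1/\alpha)$ contains $x_U$ with $G$-probability at least $1-\alpha^2$. Divide it into $n_c=2^{\mathrm{poly}(r+1/\alpha)}$ cubes of side $\alpha^3/(B^3(r+1))$. A *cell* is the set of $x$ for which $x_U$ lies in one of these small cubes. For $z,z'$ in the same small cube,
$$|\nu(z)-\nu(z')|\le1,\qquad d_{\mathrm{TV}}(G^z,G^{z'})\le\alpha^3 .$$

Call a cell $\mathcal C$ *typical* if $G(\mathcal C)\ge\alpha^2/n_c$ and its cube contains a point $z_0$ with $|\nu(z_0)|\le B^2$. By Markov's inequality, the complement of the union of the typical cells has $G$-mass at most $2\alpha^2+2/B\le3\alpha^2$. By (D1), applied to each cell and to the large cube, its $\widehat G$-mass is at most $4\alpha^2$. Some typical cell must therefore satisfy
$$P_{\mathrm{in}}(\mathcal C\cap\mathcal B)\ge\frac\alpha{20}\big(G(\mathcal C)+P(\mathcal C)\big),\tag{4}$$
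since otherwise $P_{\mathrm{in}}(\mathcal B)\le4\alpha^2+\alpha/10<\alpha/4$. Guess this cell. Restrict $P$ and $P_{\mathrm{in}}$ to $\mathcal C$, divide both by $P(\mathcal C)$, and project them onto $U^\perp$. We verify the conditions of Lemma 3.2 for these measures.

*Condition (ii).* Let $p(x_F)$ be the polynomial given by Lemma 3.1 for $G^{z_0}_F$. Fix $z$ in the small cube. A point of $\mathcal B$ with $x_U=z$ satisfies $G^z_F>2G^{z_0}_F$ or $G^{z_0}_F>\alpha^{-C_0}\gamma$. The first event has $G^z$-probability at most $2\alpha^3$. The intersection of the second event with $\{p<1\}$ has $G^z$-probability at most $2\alpha^3$. Integrating over $z$ and applying (D1) gives
$$P_{\mathrm{in}}(\mathcal C\cap\mathcal B\cap\{p<1\})\le4\alpha^3G(\mathcal C)+\epsilon_0\le\alpha^2G(\mathcal C).$$
Together with (4), this gives $P_{\mathrm{in}}(\mathcal C\cap\{p\ge1\})\ge(\alpha/20)P(\mathcal C)$.

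*Condition (i).* Let $f=\langle a,H_j(x_\perp)\rangle$ with $\|a\|=1$, and let $s=\|f\|_{L^2(G)}$. Integrate the tail of $|f|$ using (D1) up to height $s/\sqrt{\epsilon_0}$, and use (D2) above that height. This gives
$$\int_{\mathcal C}|f|\,d\widehat G\le\int_{\mathcal C}|f|\,dG+3\sqrt{\epsilon_0}\,s .$$
Apply Lemma 2.4(a) to $G_\perp$ and to each $G^z$, and take $\sqrt{\epsilon_0}\le\alpha^2/n_c$. The right side is then at most $G(\mathcal C)(CtB^3)^j$. By (4), $G(\mathcal C)\le20P(\mathcal C)/\alpha$. So (i) holds with $K_0=CtB^3/\alpha$, which does not depend on $r$.

*Extracting a vector.* Lemma 3.2 gives $j$ with $|\langle p_j,M_j\rangle|\ge\alpha^2/t$. We have $p_j\in F^{\otimes j}$, and $\|p_j\|\le(2t)^{j/2}$ by Lemma 2.4(b). Hence, in an orthonormal basis of $F$, some entry of the restriction of $M_j$ to $F$ has magnitude at least $(2tk)^{-j/2}\alpha^2/t$. Polarization loses a factor of at most $j^j/j!\le e^j$, so some unit vector $v\in F$ satisfies
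$$|\langle M_j,v^{\otimes j}\rangle|\ge(2e^2tk)^{-j/2}\alpha^2/t .$$
Guess $j$ and run $\mathrm{Contract}(M_j)$. Lemma 3.3 applies with some $K=\mathrm{poly}(1/\alpha)$ independent of $r$, and proves the claim with $\kappa=1/(5K^2)$. ∎

By (3), adding $u$ to $U$ increases $\operatorname{tr}(\Pi_U\Pi_E)$ by at least $(\zeta\kappa)^2$. This trace is at most $k$. After at most $k/(\zeta\kappa)^2=\mathrm{poly}(1/\alpha)$ steps we therefore reach a subspace $U$ with $P_{\mathrm{in}}(\mathcal B)<\alpha/4$. We guess when this happens.

Next, guess the mean and covariance of $G_U$ on a grid of inverse polynomial spacing. Since $G_U$ is $B$-regular, this gives a Gaussian $N_U$ with $\mathrm{KL}(G_U\|N_U)\le1$ whose covariance dominates $\Sigma_{UU}/2$. Return $N=N_U\otimes\gamma$. We have
$$\frac GN=\frac{G_U}{N_U}\cdot\frac{G^{x_U}_F}{\gamma}\cdot\frac{G}{G_V\otimes\gamma}.\tag{5}$$
The middle factor is at most $2\alpha^{-C_0}$ outside $\mathcal B$, and Lemma 2.2 applies to the first factor. We now check that it applies to the third.

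By (3) and Lemma 4.2, we have $|\mu_Z|\le1$ and $\|\Pi_Z\Delta_E\|\le2\zeta B$. So $\Pi_Z(\Sigma-I)$ has Frobenius norm $O(\sqrt L)$ and operator norm at most $2B^{-2}$. In particular, $\mathrm{KL}(G_Z\|\gamma)=O(L)$, and
$$\Sigma\preceq2(\Sigma_{VV}\oplus\Sigma_{ZZ})\preceq4(\Sigma_{VV}\oplus I).$$
Let $Y=\Sigma_{ZZ}^{-1/2}\Sigma_{ZV}\Sigma_{VV}^{-1/2}$. Then $\|Y\|_{\mathrm{op}}^2\le8B^{-3}\le1/2$, and
$$\mathrm{KL}(G\|G_V\otimes\gamma)=\mathrm{KL}(G_Z\|\gamma)-\tfrac12\ln\det(I-YY^\top)\le O(L)+\|Y\|^2 .$$
At most $4B^2$ eigenvalues of $\Sigma_{VV}$ are below $1/2$, and all of them are at least $1/B$. Therefore
$$\|Y\|^2\le2\big(2\|\Sigma_{ZV}\|^2+4B^3\|\Sigma_{ZV}\|_{\mathrm{op}}^2\big)=O(L).$$

By Lemma 2.2 and (D1), the first and third factors of (5) are at most $\alpha^{-C}$ outside a set of $P_{\mathrm{in}}$-mass $2\alpha^4+2\epsilon_0$. Since $\alpha/2-\alpha/4-2\alpha^4-2\epsilon_0\ge\alpha/5$, statement (1) follows. None of the constants in these final bounds depends on $b$. ∎

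## 5 Proof of Theorem 1.2

Attach an independent vector $g\sim\gamma$ to every point of $T$. For the analysis, do the same for $S\setminus T$. The pairs $(x,g)$ with $x\in S$ are i.i.d. samples from $G\otimes\gamma$, and $|S|\ge\alpha n$. By Lemma 2.6, we may assume that they are representative.

Let $P$ be uniform on $T$. Let $P_{\mathrm{in}}$ be the uniform measure of total mass $\alpha$ on $S\cap T$. By Definition 1.1, these form an instance. Set
$$\rho=\alpha^{-7},\qquad\eta=\alpha^{4C_1+20},\qquad B=\eta^{-2}.$$
Because $C_1$ does not depend on $B$, this choice is not circular.

> **Algorithm 1 (A single run).** Starting from $P$, repeat the following.
>
> 1. Apply an affine map to the points $x$ so that $\bar P=P/|P|$ has mean $0$ and covariance $I$.
> 2. By a top eigenvector computation, find a symmetric $A$ with $\|A\|=1$ that maximizes the variance of $Q=x^\top Ax$ under $\bar P$. If this variance is at most $\alpha^{-18}$, go to Step 3. Otherwise, let $q_-$ be the least $q$ with $P(Q\le q)\ge\alpha/10$, and let $q_+$ be the greatest $q$ with $P(Q\ge q)\ge\alpha/10$.
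>    - (a) If $q_+-q_-\le2\rho$, filter with the score $(Q-q_-)^2$ and return to Step 1.
>    - (b) Otherwise, delete one of $\{Q\le q_-\}$ and $\{Q\ge q_+\}$, chosen at random, and return to Step 1.
> 3. Choose one of the following at random.
>    - (a) Run Proposition 4.1 on $P$. Return its output, expressed in the original coordinates.
>    - (b) Run Proposition 4.1 on the points $\sqrt{1-\eta^2}\,x+\eta g$, with the weights of $P$. Let $\mu'$ be the mean of its output, and let $u$ be a bottom unit eigenvector of its covariance. Put $c=\langle u,\mu'\rangle/\sqrt{1-\eta^2}$. Delete all points with $|\langle u,x\rangle-c|>1/2$, and return to Step 1.

The calls to Proposition 4.1 work on copies of $P$. We abandon a run if an operation is undefined, or if Step 3 is reached more than $\alpha^{-20}+1$ times. Steps 2(a) and 2(b) each delete a point, so a run takes time $n^{O(1)}$.

### 5.1 A Single Run Succeeds with Dimension-Independent Probability

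**Lemma 5.1.** *With probability at least $2^{-\mathrm{poly}(1/\alpha)}$, Algorithm 1 returns a Gaussian $N$ that satisfies (1) for the original instance.*

*Proof.* Call a step *safe* if the inlier mass it removes is at most $\alpha^2$ times the total mass it removes. As long as all steps are safe, $|P_{\mathrm{in}}|\ge\alpha-\alpha^2$, so we still have an instance. By (D1), $P$ is then not supported on a hyperplane, and Step 1 is well defined. Write $G=\mathcal N(\mu,\Sigma)$ in the current coordinates.

*Step 1.* Let $v$ be a unit vector. By Fact 2.1(c) and (D1), the inequality $\langle v,x\rangle^2\ge\Omega(\alpha^2)\,\mathbf E_G\langle v,x\rangle^2$ holds on a set of $P_{\mathrm{in}}$-mass at least $\alpha/4$. Since $\bar P\ge P_{\mathrm{in}}$ has second moment $I$, we get $\Sigma+\mu\mu^\top\preceq\alpha^{-4}I$.

Consequently, every $Q=x^\top Ax$ with $A$ symmetric and $\|A\|=1$ has $\mathbf{Var}_GQ\le6\alpha^{-8}$. Write $\bar q=\mathbf E_GQ$. By Chebyshev's inequality and (D1),
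$$P_{\mathrm{in}}(|Q-\bar q|>\rho)\le7\alpha^6,\qquad P_{\mathrm{in}}(|Q-\bar q|\le\rho)\ge\alpha/4 .\tag{6}$$

*Step 2(a).* By (6), $q_-\le\bar q+\rho$ and $q_+\ge\bar q-\rho$. Thus $|\bar q-q_-|\le3\rho$. By (D2), the inlier score is at most $2(6\alpha^{-8}+9\rho^2)\le20\alpha^{-14}$. The total score is at least $|P|\alpha^{-18}\ge\alpha^{-17}/2$. The step is therefore safe.

*Step 2(b).* At least one of the two sets is disjoint from $\{|Q-\bar q|\le\rho\}$. By (6), deleting that set is safe, and we choose it with probability at least $1/2$. Each deletion removes mass at least $\alpha/10$, so this step occurs at most $10/\alpha$ times.

*Entering Step 3.* Now every $Q$ as above has mean $\operatorname{tr}A$ and variance at most $\alpha^{-18}$ under $\bar P$. By (6) and Chebyshev's inequality,
$$|\langle A,\Sigma+\mu\mu^\top-I\rangle|=|\bar q-\operatorname{tr}A|\le\rho+2\alpha^{-19/2}.$$
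Hence $\|\Sigma-I\|\le\alpha^{-10}$ and $|\mu|\le\alpha^{-2}$.

If $\Sigma\succeq\eta^2I$, then $G$ is $B$-regular. We choose Step 3(a) with probability $1/2$, and Proposition 4.1 gives (1). The original inlier measure dominates the current one, so the lemma follows in this case.

*Step 3(b).* Suppose instead that $\Sigma$ has an eigenvalue below $\eta^2$, and that we choose Step 3(b). The noisy points form an instance for
$$G^\eta=\mathcal N\big(\sqrt{1-\eta^2}\,\mu,\ (1-\eta^2)\Sigma+\eta^2I\big),$$
which is $B$-regular. If Proposition 4.1 succeeds, then (1) and (D1) show that its output $N$ has overlap at least $\omega:=\alpha^{C_1+2}$ with $G^\eta$.

In some direction, $G^\eta$ has standard deviation at most $\sqrt2\,\eta$. By Lemma 2.3, the standard deviation of $N$ along $u$ is $O(\eta\omega^{-3/2})$. Applying Lemma 2.3 again, along $u$, gives $\mathbf E_{y\sim G^\eta}\langle u,y-\mu'\rangle^2=O(\eta^2\omega^{-7})$. By the choice of $\eta$,
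$$\mathbf E_G(\langle u,x\rangle-c)^2\le\alpha^{23}.$$
So the deletion removes inlier mass at most $4\alpha^{23}+\epsilon_0\le\alpha^{22}$.

We now bound the total mass removed from below. Let $X=\langle u,x\rangle-c$ under $\bar P$. Then $\mathbf EX^2\ge1$. Taking $A=uu^\top$ shows that $\mathbf E_{\bar P}\langle u,x\rangle^4\le1+\alpha^{-18}$. Since $|c|\le2\alpha^{-2}$, we get $\mathbf EX^4\le20\alpha^{-18}$. By Cauchy–Schwarz,
$$\tfrac34\le\mathbf E\big[X^2\mathbf 1_{|X|>1/2}\big]\le\sqrt{20\alpha^{-18}\,\bar P(|X|>1/2)}.$$
The deleted mass is therefore at least $|P|\alpha^{18}/40\ge\alpha^{20}$. The step is safe, and it can occur in this way at most $\alpha^{-20}$ times.

In total we need $\mathrm{poly}(1/\alpha)$ random events to occur. Each has conditional probability at least $2^{-\mathrm{poly}(1/\alpha)}$ given the previous ones. ∎

### 5.2 Reducing the List Size

**Lemma 5.2.** *Let $N_1,\dots,N_M$ be nondegenerate Gaussians, one of which satisfies (1). In time $\mathrm{poly}(n,d,M)$ one can select at most $40/\alpha$ of them so that some selected Gaussian has overlap at least $\alpha^{2C_1+8}$ with $G$.*

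*Proof.* Let $K=\alpha^{-C_1}$, $K'=K/\alpha^5$ and $a=\alpha/20$. Define $A_{ij}=\{N_j>K'N_i\}$, and note that $N_i(A_{ij})\le1/K'$.

For each $i$, start with $T_i=T$. While some $j$ satisfies $P(T_i\cap A_{ij})\ge a^2/4$, remove $A_{ij}$ from $T_i$. There are at most $4/a^2$ removals for each $i$. Then go through the indices in order, and select $i$ if the set
$$R_i=T_i\cap\bigcap_{j\text{ already selected}}A_{ji}$$
has $P$-mass at least $a$.

*List size.* If $j$ is selected before $i$, then $R_j\cap R_i\subseteq T_j\cap A_{ji}$, which has mass less than $a^2/4$. Suppose that $m=\lfloor2/a\rfloor+1$ indices were selected. The union of their sets $R_i$ would have mass at least
$$ma-\binom m2\frac{a^2}4\ge\frac{3ma}4>1,$$
which is impossible. So at most $2/a=40/\alpha$ indices are selected.

*Overlap.* Let $N_i$ satisfy (1), and put $\Gamma=\{G\le KN_i\}$. If $i$ is selected, then $\mathrm{ov}(G,N_i)\ge G(\Gamma)/K\ge\alpha/(6K)$, and we are done.

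Suppose that $i$ is not selected. For every $j$ we have $G(\Gamma\cap A_{ij})\le K/K'=\alpha^5$, so $P_{\mathrm{in}}(\Gamma\cap A_{ij})\le2\alpha^5$ by (D1). Therefore
$$P_{\mathrm{in}}(\Gamma\cap T_i)\ge\alpha/5-8\alpha^5/a^2\ge3\alpha/20 .$$
Since $P(R_i)<\alpha/20$, inlier mass at least $\alpha/10$ lies in $(\Gamma\cap T_i)\setminus R_i$. Some selected $j$ thus satisfies $P_{\mathrm{in}}(\Gamma\setminus A_{ji})\ge\alpha^2/400$. By (D1), $G(\Gamma\setminus A_{ji})\ge\alpha^2/500$. On this set, $G\le KN_i\le KK'N_j$. Hence
$$\mathrm{ov}(G,N_j)\ge\frac{\alpha^2}{500KK'}\ge\alpha^{2C_1+8}.\qquad∎$$

*Proof of Theorem 1.2.* The sample is representative with probability at least $0.995$. On this event, run Algorithm 1 independently $2^{\mathrm{poly}(1/\alpha)}$ times, using the same vectors $g$. By Lemma 5.1, some output satisfies (1) with probability at least $0.995$. Now apply Lemma 5.2 to the outputs. Since $t=O(1/\alpha^2)$, the required sample size, the tensor sizes and the number of runs are all at most $n$ when $C$ is large enough. The total running time is $n^{O(1)}$. ∎

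## 6 Lower Bounds

Let $d$ be large. A union bound over random unit vectors gives a set $\mathcal V$ of $\lfloor e^{\sqrt d/4}\rfloor$ unit vectors whose pairwise inner products are at most $d^{-1/4}$ in absolute value. For $\sigma\in(0,1)$ and $v\in\mathcal V$, let
$$G_v=\mathcal N\big(0,\ I-(1-\sigma^2)vv^\top\big).$$

**Lemma 6.1.** *If $\sigma\le\omega^4/100$, then any distribution $N$ has overlap at least $\omega$ with at most $3/\omega$ of the Gaussians $G_v$.*

*Proof.* For distinct $u,v\in\mathcal V$, the slab $\{|\langle u,x\rangle|\le\sqrt\sigma\}$ has $G_u$-mass at least $1-\sigma$ and $G_v$-mass at most $\sqrt\sigma$. So $\mathrm{ov}(G_u,G_v)\le2\sqrt\sigma$.

Suppose that $N$ has overlap at least $\omega$ with $s=\lceil2/\omega\rceil\le3/\omega$ of them. The corresponding measures $\min(N,G_v)$ are all dominated by $N$. Inclusion–exclusion gives $1\ge s\omega-s^2\sqrt\sigma\ge2-9/10$, a contradiction. ∎

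*Proof of Theorem 1.3.* Write $m=2k+1$, and let $h_i$ be the orthonormal Hermite polynomials. The $m$-point Gauss–Hermite quadrature rule defines a random variable $Y$ that matches the first $2m-1$ moments of $\mathcal N(0,1)$. It has an atom at $0$ of mass $1/\sum_{i<m}h_i(0)^2$ [Sze39]. Using $h_{2i}(0)^2=\binom{2i}i4^{-i}$ and $h_{2i+1}(0)=0$, this mass equals
$$\prod_{i=1}^k\frac{2i}{2i+1}\ \ge\ \Big(\prod_{i=1}^k\frac{2i-1}{2i+1}\Big)^{1/2}=\frac1{\sqrt m}\ \ge\ \alpha .$$

Set $\sigma=\omega^4/100$. Let $P_v$ be standard Gaussian on $v^\perp$ and, independently, distributed as $\sqrt{1-\sigma^2}\,Y+\sigma Z$ along $v$, where $Z\sim\mathcal N(0,1)$. Then $P_v\ge\alpha G_v$. The ratio $P_v/\gamma$ is bounded, and by moment matching it has the form
$$P_v/\gamma=1+\sum_{j\ge2m}a_jh_j(\langle v,x\rangle).$$
Here $\chi=\sum_ja_j^2$ is finite and depends only on $\alpha$ and $\omega$. For distinct $u,v\in\mathcal V$,
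$$\mathbf E_\gamma\big[(P_u/\gamma-1)(P_v/\gamma-1)\big]=\sum_{j\ge2m}a_j^2\langle u,v\rangle^j\le\chi d^{-m/2}.$$

Suppose that all queries have tolerance at least $\tau=\sqrt{2\chi}\,d^{-m/4}$. Fix a query $f$, and suppose that $s$ vectors $v$ satisfy $\mathbf E_{P_v}f-\mathbf E_\gamma f>\tau$. Summing over them and applying Cauchy–Schwarz gives
$$s^2\tau^2\le s\chi+s^2\chi d^{-m/2},$$
so $s\le d^{m/2}$. The same bound holds for deviations of the opposite sign.

Fix the algorithm's randomness, and answer each query $f$ with $\mathbf E_\gamma f$. If there are at most $e^{\sqrt d/10}$ queries, these answers are valid for all but $2d^{m/2}e^{\sqrt d/10}$ vectors $v$. By Lemma 6.1, the resulting list is correct for at most $3e^{\sqrt d/10}/\omega$ vectors. Both counts are $o(|\mathcal V|)$. For a uniformly random $v\in\mathcal V$, the algorithm therefore succeeds with probability $o(1)$. ∎

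**Remark 6.2 (List size and overlap).** Consider the uniform mixture of $\lfloor1/(2\alpha)\rfloor$ identity-covariance Gaussians with sufficiently distant means. A large sample from it is, with high probability, an $\alpha$-corrupted sample from each component. By Lemma 2.3, no Gaussian has overlap $\omega$ with two of the components. So $\Omega(1/\alpha)$ hypotheses are needed for any fixed $\omega>0$.

Next, let $\alpha<1/200$ and $\sigma=2\alpha$. Then $\gamma\ge2\alpha G_v$ for every $v$. A large sample from $\gamma$ can therefore be generated, with high probability, as an $\alpha$-corrupted sample from a random $G_v$, while carrying no information about $v$. By Lemma 6.1, no list whose size is independent of $d$ can guarantee overlap $(200\alpha)^{1/4}$, whatever the running time.

## References

- **[ACCLM26]** A. Arulandu, S. Chen, Z. Chen, J. Li, E. Ma. Finding Gaussian structure in bosonic states. arXiv:2610.06810, 2026.
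- **[BBV08]** M.-F. Balcan, A. Blum, S. Vempala. A discriminative framework for clustering via similarity functions. STOC 2008.
- **[BK21]** A. Bakshi, P. Kothari. List-decodable subspace recovery: dimension independent error in polynomial time. SODA 2021.
- **[BKS15]** B. Barak, J. Kelner, D. Steurer. Dictionary learning and tensor decomposition via the sum-of-squares method. STOC 2015.
- **[CCKL25]** Z. Chen, S. Compton, D. Kane, J. Li. High-accuracy list-decodable mean estimation. arXiv:2511.17822, 2025.
- **[CSV17]** M. Charikar, J. Steinhardt, G. Valiant. Learning from untrusted data. STOC 2017.
- **[DIKZ25]** I. Diakonikolas, G. Iakovidis, D. Kane, N. Zarifis. Robust learning of multi-index models via iterative subspace approximation. 2025.
- **[DKKLMS16]** I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
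- **[DKLPP23]** I. Diakonikolas, D. Kane, J. Lee, A. Pensia, T. Pittas. A spectral algorithm for list-decodable covariance estimation in relative Frobenius norm. arXiv:2305.00966, 2023.
- **[DKPPS21]** I. Diakonikolas, D. Kane, A. Pensia, T. Pittas, A. Stewart. Statistical query lower bounds for list-decodable linear regression. NeurIPS 2021.
- **[DKRS23]** I. Diakonikolas, D. Kane, L. Ren, Y. Sun. SQ lower bounds for non-Gaussian component analysis with weaker assumptions. NeurIPS 2023.
- **[DKS17]** I. Diakonikolas, D. Kane, A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. FOCS 2017.
- **[DKS18]** I. Diakonikolas, D. Kane, A. Stewart. List-decodable robust mean estimation and learning mixtures of spherical Gaussians. STOC 2018.
- **[IK22]** M. Ivkov, P. Kothari. List-decodable covariance estimation. STOC 2022.
- **[KKK19]** S. Karmalkar, A. Klivans, P. Kothari. List-decodable linear regression. NeurIPS 2019.
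- **[MSS16]** T. Ma, J. Shi, D. Steurer. Polynomial-time tensor decompositions with sum-of-squares. FOCS 2016.
- **[OD14]** R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- **[RY20]** P. Raghavendra, M. Yau. List decodable learning via sum of squares. SODA 2020.
- **[Sze39]** G. Szegő. *Orthogonal Polynomials*. American Mathematical Society, 1939.
- **[Ver18]** R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.

## Appendix A: Omitted Proofs from Section 2

**Proof of Lemma 2.2.** After an affine map, $N=\gamma$ and $G=\bigotimes_i\mathcal N(\nu_i,\sigma_i^2)$ with $\sigma_i^2\le4$. Writing $x_i=\nu_i+\sigma_iy_i$ with $y\sim\gamma$, we have
$$\ln\frac GN=\mathrm{KL}(G\|N)+\sum_i\Big(\frac{\sigma_i^2-1}2(y_i^2-1)+\nu_i\sigma_iy_i\Big).$$
For $\sigma^2\le4$ we have $(\sigma^2-1)^2\le C(\sigma^2-1-\ln\sigma^2)$. Thus $\sum_i(\sigma_i^2-1)^2$ and $\sum_i\nu_i^2\sigma_i^2$ are both $O(D)$. Fact 2.1(b) bounds the sum by $O(\sqrt{LD}+L)=O(D)$ with probability $1-\alpha^4$. ∎

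**Proof of Lemma 2.3.** Taking marginals does not decrease the overlap. The interval of radius $2\sigma/\sqrt\omega$ about $a$ has mass at least $1-\omega/4$ under the first marginal. It therefore has mass at least $3\omega/4$ under the second. The density of the second marginal is at most $1/(\sqrt{2\pi}\,\sigma')$, which gives the first claim. If this interval were disjoint from the corresponding interval about $a'$, the overlap would be at most $\omega/2$. This gives the second claim. ∎

**Proof of Lemma 2.4.** (a) Let $\Delta=\Sigma-I$. We have
$$\mathbf E_Ge^{\langle\xi,x\rangle-|\xi|^2/2}=e^{\langle\xi,\mu\rangle+\xi^\top\Delta\xi/2}.$$
Comparing coefficients gives
$$\|\mathbf E_GH_i\|\le\sqrt{i!}\sum_{r+2s=i}\frac{B^{r+s}}{r!\,s!\,2^s}\le e^{3/2}\sqrt{i!}\,B^i .$$
For $f=\langle a,H_j\rangle$, Fact 2.1(a) gives $\|f^2\|_{L^2(\gamma)}\le3^j$. Expanding $f^2$ in Hermite tensors and applying Cauchy–Schwarz,
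$$\mathbf E_Gf^2\le3^j\Big(\sum_{i\le2j}\|\mathbf E_GH_i\|^2\Big)^{1/2}\le(CjB)^{2j}.$$

(b) Assume $p_j\ne0$, and let $f=\langle p_j,H_j\rangle/\|p_j\|$. Hölder's inequality, interpolation and Fact 2.1(a) give
$$\|p_j\|=\mathbf E_\gamma[pf]\le\|p\|_{2t/(2t-1)}\|f\|_{2t}\le\|p\|_1^{1-1/t}\|p\|_2^{1/t}(2t)^{j/2}\le e(2t)^{j/2}\|p\|_1 .$$
Since $p\ge0$, we have $\|p\|_1=\mathbf E_\gamma p$. ∎

**Proof of Lemma 2.6.** The sets in (D1) are intersections of $r_0$ halfspaces in a feature space of dimension at most $(2d+1)^{2t}$. Their VC dimension is $O\big((2d+1)^{2t}r_0\log r_0\big)$. By the VC inequality, (D1) holds with probability $0.999$ once the sample size is a large constant times this dimension divided by $\epsilon_0^2$.

For (D2), we may assume that the Gaussian is standard. Let $\Gamma$ be the empirical Gram matrix of the orthonormal Hermite polynomials of degree at most $t$. There are at most $(2d+1)^t$ of them. By Fact 2.1(a), for a sample of size $n'$,
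$$\mathbf E\|\Gamma-I\|^2\le9^t(2d+1)^{2t}/n'.$$
By Markov's inequality, $\Gamma\preceq2I$ with probability $0.999$ at the stated sample size. This is (D2). ∎
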